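# How Special Is the Logit? Differencing Out Fixed Effects in Binary Panels under General Error Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a binary choice panel with two periods and bounded covariates, only logistic errors allow the fixed effect to be differenced out. Longer panels are known to admit some further distributions, but the full set has remained unknown. We characterize this set among all distributions with a positive, bounded, continuous density. Differencing is possible for some panel length if and only if every translate of the distribution function is, on one of finitely many intervals, a ratio of two functions from a fixed finite-dimensional space. Elsewhere the distribution is unrestricted. The same condition determines whether a long enough panel guarantees positive semiparametric information. We then locate the panel length at which the logit stops being special. With four periods, every continuous distribution is a uniform limit of smooth distributions under which the whole slope vector is point identified and has an explicit root-$n$ normal estimator. With three or fewer periods, no distribution in a neighborhood of the normal admits differencing.

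## 1 Introduction

Panel data allow a researcher to control for permanent differences between units without modeling them. For binary outcomes, the standard model is

$$
Y_t=\mathbf 1\{X_t'\beta+\alpha\ge\varepsilon_t\},\qquad t=1,\dots,T, \tag{1.1}
$$

where the errors are i.i.d. with distribution function $F$ and independent of $(X,\alpha)$, and the law of the fixed effect $\alpha$ given $X$ is unrestricted. We call $F$ the link. If the link is logistic, conditioning on $\sum_tY_t$ removes $\alpha$. Chamberlain (2010) proved that, with two periods and bounded covariates, no other link guarantees point identification or positive information.

This paper asks which links allow the fixed effect to be removed when the panel is longer. Removing it means finding a nonzero function of the outcomes whose mean is zero at every value of $\alpha$. Equivalently, the conditional expectation operator that maps functions of $Y$ to functions of $\alpha$ must fail to be injective. The known examples are the generalized logistic links of Johnson (2004) and Davezies, D'Haultfœuille, and Mugnier (2023). The latter authors point out that their class is not dense, and they leave open which other links solve the underlying functional equation.

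Our first result is that four periods suffice for a dense set of links. Suppose that the log odds of $F$ are linear with slope $\lambda$ except on short, regularly spaced intervals, where they may rise faster in an arbitrary way. Let $g_{12}$ and $g_{34}$ be the usual logit moment functions for periods $(1,2)$ and $(3,4)$. Neither has mean zero. For suitable covariates, however, no value of $\alpha$ places both pairs of indices in the exceptional intervals. Hence

$$
\mathbb E[g_{12}g_{34}\mid X,\alpha]=\mathbb E[g_{12}\mid X,\alpha]\,\mathbb E[g_{34}\mid X,\alpha]=0 .
$$

The factor that vanishes changes with $\alpha$, and the researcher need not know which one it is. We show that this equality and two inequalities identify $\beta$, including its scale, and we construct a root-$n$ normal estimator. Links of this form approximate every continuous distribution function uniformly.

Our second result is that products of this kind account for every link that admits differencing. A link does so for some $T$ exactly when finitely many local finite-dimensional descriptions, which we call patches, cover all values of the fixed effect. The Laplace link and all spline links on a regular grid satisfy this condition, and the probit does not. The condition is also necessary and sufficient for a long enough panel to guarantee positive information.

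Our third result is that four is the exact threshold for density. With $T\le3$, differencing forces the link to be analytic outside at most four points, and this excludes a whole neighborhood of the probit.

### 1.1 Related literature

The conditional logit goes back to Rasch (1960), and Manski (1987) identifies the direction of $\beta$ without a known link. Johnson (2004) shows that identification and positive information require a linear restriction on the choice probabilities, and Bonhomme (2012) develops such restrictions into the method of functional differencing. We use their reduction of the statistical problem to a null space and determine when this null space is nontrivial.

The closest work is Davezies et al. (2023). They obtain moment conditions when the odds or the inverse odds are a positive combination of at most $T-1$ exponentials. With continuous covariates, these moments identify relative effects and leave finitely many candidates for the scale. Zhu (2022) shows that a periodic derivative of the log odds gives identification on an open set of parameter values. Our exceptional intervals are periodically placed, but the link need not repeat itself on them. Table 1 compares the results on moment conditions.

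**Table 1. Links known to admit differencing**

| Work | Periods | Links | Necessity |
|---|---|---|---|
| Chamberlain (2010) | $2$ | Logistic | Yes |
| Johnson (2004) | $3$ | Odds with two exponentials | No |
| Davezies et al. (2023) | $T$ | Odds or inverse odds with $T-1$ exponentials | No |
| This paper | $4$ | A dense set | Density fails for $T\le3$ |
| This paper | Some finite $T$ | Links covered by finitely many patches | Yes |

Counting the dimension of a space of polynomials to obtain moment conditions is familiar from dynamic logit models (Honoré and Weidner, 2025). Our necessity proof removes one period at a time, as in the usual proof of the lemma of Sauer (1972). That an addition law forces local analyticity is a classical theme, going back at least to Ritt (1927), and we prove the version that we need.

### 1.2 Outline

Section 2 characterizes the links that admit differencing. Section 3 treats identification and estimation with four periods, and Section 4 establishes the threshold. Section 5 concludes. Appendices A, B, and C contain the proofs for Sections 2, 3, and 4.

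## 2 Differencing with a general link

This section determines when the fixed effect can be removed in some finite panel. Section 2.1 defines moment functions and information, Section 2.2 introduces the patch condition, and Section 2.3 gives the characterization.

### 2.1 Setting

A *link* is a distribution function $F$ with a positive, bounded, continuous density $f$. The covariates $X_t$ lie in the closure of a bounded open convex set $\mathcal X\subset\mathbb R^K$, and $\beta\ne0$. The set $I=\{x'\beta:x\in\mathcal X\}$ is then a bounded open interval. For $x=(x_1,\dots,x_T)$, we write $x\beta=(x_t'\beta)_{t\le T}$.

Every function on $\{0,1\}^T$ extends uniquely to a polynomial of degree at most one in each variable. Let $\mathcal M_T$ be the $2^T$-dimensional space of these polynomials, and write $F(v+\alpha)=(F(v_t+\alpha))_{t\le T}$. Conditional independence gives $\mathbb E[M(Y)\mid X,\alpha]=M(F(X\beta+\alpha))$. Define

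$$
N(v)=\{M\in\mathcal M_T:M(F(v+\alpha))=0\text{ for all }\alpha\in\mathbb R\},\qquad Z_T=\{v\in I^T:N(v)\ne\{0\}\}.
$$

The link *admits differencing with $T$ periods* if there is a continuous map $v\mapsto M_v\in N(v)$ on $I^T$ that is not identically zero. By Lemma A.1 and multiplication by a cutoff function, this holds exactly when $Z_T$ has nonempty interior.

We call a law of $(X,\alpha)$ a *regular design* if it has two properties. First, $X$ is absolutely continuous with support $\overline{\mathcal X}^{\,T}$. Second, the conditional law $\pi(\cdot\mid x)$ of $\alpha$ has support $\mathbb R$ and is weakly continuous in $x$ on $\overline{\mathcal X}^{\,T}$.

Let $\ell$ be the score for $\beta$, which is bounded in a regular design. The nuisance scores are the conditional means given $(Y,X)$ of bounded mean-zero functions of $(X,\alpha)$. A mean-zero function $M(Y,X)$ is orthogonal to all of them exactly when $\mathbb E[M\mid X,\alpha]=0$. The efficient score is therefore the projection of $\ell$ on

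$$
\mathcal N=\{M\in L^2:M(\cdot,X)\in N(X\beta)\text{ almost surely}\}. \tag{2.1}
$$

Its covariance matrix $\mathcal J$ is the semiparametric information. If $\mathcal J=0$, no regular root-$n$ estimator exists (van der Vaart, 1998, Chapter 25).

### 2.2 The patch condition

A *patch* is a pair $(J,V)$, where $J\subset I$ is an open interval and $V$ is a finite-dimensional space of $C^1$ functions on $J$ in which only the zero function vanishes on a subinterval. A value $\alpha$ *fits* the patch if there are $u,w\in V$ with $w\ne0$ and

$$
w(s)F(\alpha+s)=u(s)\qquad\text{for all }s\in J. \tag{2.2}
$$

**Assumption 2.1 (Patch condition).** *There are finitely many patches such that every $\alpha\in\mathbb R$ fits at least one of them.*

Assumption 2.1 restricts the link on only a part of each window $\alpha+I$. That part may change with $\alpha$, and the link is free on the rest of the window.

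**Example 2.1 (Links that satisfy the condition).** A generalized logistic link with odds $\sum_kc_ke^{\lambda_ks}$ needs one patch, with $V$ spanned by $1$ and the functions $e^{\lambda_ks}$.

For the Laplace link, take two disjoint intervals $J_1,J_2\subset I$ and $V=\operatorname{span}\{1,e^s,e^{-s}\}$. At least one of $\alpha+J_1$ and $\alpha+J_2$ avoids the origin, so $\alpha$ fits one of the two patches.

Finally, suppose that $F$ is a polynomial of degree at most $r$ between consecutive points of a grid $d\mathbb Z$. Take disjoint $J_1,J_2$ inside an interval shorter than $d$, and let $V$ consist of the polynomials of degree at most $r$. The condition holds whatever the coefficients of the pieces are.

**Example 2.2 (Probit).** For $F=\Phi$, the set $Z_T$ lies in finitely many hyperplanes for every $T$. Indeed, for $S\subset\{1,\dots,T\}$ and $\alpha\to\infty$,

$$
\log\prod_{t\in S}\{1-\Phi(v_t+\alpha)\}=-\tfrac12|S|\alpha^2-\alpha\sum_{t\in S}v_t+O(\log\alpha).
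$$

If distinct subsets of equal size have distinct sums, the ratio of any two of these $2^T$ products tends to zero or infinity. The products are then linearly independent, so $N(v)=\{0\}$.

### 2.3 Characterization result

**Theorem 2.1 (Links that admit differencing).** *For any link $F$, the following are equivalent.*

1. *Assumption 2.1 holds.*
2. *For some $T$, the link admits differencing with $T$ periods.*

*If $K\ge2$, they are also equivalent to each of the following.*

3. *For some $T$, every regular design satisfies $h'\mathcal Jh>0$ for all $h\notin\operatorname{span}(\beta)$.*
4. *For some $T$, every regular design satisfies $\mathcal J\ne0$.*

Statement (3) says that relative effects have positive information, and it holds with one panel length for all regular designs. When Assumption 2.1 fails, the theorem gives for each $T$ a regular design with zero information. The next result extends this conclusion to every regular design, unless the failure arises only as $|\alpha|\to\infty$.

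**Proposition 2.1 (Zero information in every design).** *Suppose that at least one of the following holds.*

1. *Some bounded interval of values of $\alpha$ is not covered by finitely many patches.*
2. *For some $\alpha_0$, the link is real analytic at no point of $\alpha_0+I$.*

*Then, for every $T$, the set $Z_T$ has Lebesgue measure zero and $\mathcal J=0$ in every regular design.*

Thus one window without any point of analyticity destroys all information at every panel length. By contrast, Theorem 2.1 allows arbitrary behavior on most of every window.

## 3 Identification, estimation, and inference with four periods

This section estimates the whole vector $\beta$ for an infinite-dimensional class of links when $T=4$. The covariates may be discrete or continuous, and the design need not be regular. Section 3.1 gives the identification result, and Section 3.2 gives the estimator and its limit distribution.

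### 3.1 Assumptions and identification

Let $L=\log\{F/(1-F)\}$.

**Assumption 3.1 (Logistic shape outside short intervals).** *There are known constants $\lambda>0$ and $0<\eta<d$ such that $L'\ge\lambda$ everywhere and $L'=\lambda$ outside $H=\bigcup_{j\in\mathbb Z}(jd,jd+\eta)$. The function $L'$ is not constant.*

Assumption 3.1 leaves the size and shape of the additional rise on each interval of $H$ unrestricted. Neither needs to be known.

Let $B$ be a known compact set with $\beta$ in its interior. Let $\mathcal D$ be the open set of $x$ such that, for every $b\in B$, the indices $v=xb$ satisfy

$$
v_1<v_2,\qquad v_2+\eta<v_3<v_4,\qquad v_4+\eta<v_1+d. \tag{3.1}
$$

**Assumption 3.2 (Variation in the covariates).** *The support of $X$ contains points $x^1,\dots,x^K\in\mathcal D$ with $x_2^k-x_1^k=x_4^k-x_3^k=z_k$, where $z_1,\dots,z_K$ are linearly independent.*

Section 4 verifies Assumption 3.2 for continuous covariates. It also holds for a trend and a binary covariate, $X_t=(t,\tilde X_t)$, if the paths $(0,0,0,0)$ and $(0,1,0,1)$ have positive probability, $b_1>|b_2|+\eta$ on $B$, and $d$ is large. In that design every index increases in every period, so comparing signs across periods cannot identify the slope.

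Write $a_1(b)=e^{\lambda(X_2-X_1)'b}$ and $a_2(b)=e^{\lambda(X_4-X_3)'b}$, and define

$$
g_{12}(b)=(1-Y_1)Y_2-a_1(b)Y_1(1-Y_2),\qquad g_{34}(b)=(1-Y_3)Y_4-a_2(b)Y_3(1-Y_4),
$$

$$
m_0(b)=g_{12}(b)g_{34}(b),\qquad m_1(b)=g_{12}(b)Y_3(1-Y_4),\qquad m_2(b)=Y_1(1-Y_2)g_{34}(b).
$$

Choose $\rho>0$ such that any vectors $\tilde z_1,\dots,\tilde z_K$ with $|\tilde z_k-z_k|\le\rho$ are linearly independent. Let $\mathcal D_k\subset\mathcal D$ be an open ball around $x^k$ on which both $x_2-x_1$ and $x_4-x_3$ are within $\rho$ of $z_k$. Set $\mathcal D_0=\bigcup_k\mathcal D_k$.

**Theorem 3.1 (Identification with four periods).** *Under Assumptions 3.1 and 3.2, for every law of $\alpha$ given $X$, the vector $\beta$ is the only $b\in B$ such that*

$$
\mathbb E[m_0(b)\mid X]=0,\qquad \mathbb E[m_1(b)\mid X]\ge0,\qquad \mathbb E[m_2(b)\mid X]\ge0 \tag{3.2}
$$

*almost surely on $\{X\in\mathcal D_0\}$.*

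The equality in (3.2) is the product moment described in the introduction. The two inequalities exclude its false roots. Since (3.2) involves the link only through $(\lambda,\eta,d)$, identification holds even when the rest of the link is unknown.

### 3.2 Estimator and asymptotic normality

Let $\widehat{\mathbb E}$ denote the mean over an i.i.d. sample of size $n$. Enumerate the half-open dyadic cubes contained in $\mathcal D_0$ as $R_1,R_2,\dots$, and let $r_-=\max(-r,0)$. A preliminary estimator $\tilde\beta$ minimizes over $B$ the criterion

$$
\widehat Q(b)=\sum_{j\ge1}2^{-j}\Big\{\big|\widehat{\mathbb E}[m_0(b)\mathbf 1\{X\in R_j\}]\big|+\sum_{i=1}^2\big(\widehat{\mathbb E}[m_i(b)\mathbf 1\{X\in R_j\}]\big)_-\Big\}.
$$

As in Domínguez and Lobato (2004), using a determining family of instruments preserves global identification. Let $\psi(b)=(m_0(b)\mathbf 1\{X\in\mathcal D_k\})_{k\le K}$. The estimator $\widehat\beta$ is a root of $\widehat{\mathbb E}[\psi(b)]=0$ in $B$ closest to $\tilde\beta$, and it equals $\tilde\beta$ if there is no root.

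**Theorem 3.2 (Asymptotic normality).** *Suppose that Assumptions 3.1 and 3.2 hold and that the law of $\alpha$ given $X$ has support $\mathbb R$ almost surely. Then $\Gamma=\mathbb E[\partial\psi(\beta)/\partial b']$ is nonsingular, and*

$$
\sqrt n(\widehat\beta-\beta)\Rightarrow \mathrm N\big(0,\ \Gamma^{-1}\mathbb E[\psi(\beta)\psi(\beta)']\,\Gamma'^{-1}\big).
$$

*The sample analogue of the covariance matrix is consistent.*

The estimator requires neither smoothing nor estimation of the link.

## 4 The threshold at four periods

This section shows that the links of Section 3 are dense and that shorter panels have no such class. We return to the setting of Section 2.1 and let $B$ be any compact set that contains $\beta$ in its interior and lies in a half-space $\{b:\omega'b>0\}$.

**Theorem 4.1 (Four periods are necessary and sufficient for density).**

1. *For every continuous distribution function $F_0$ and every $\epsilon>0$, there is a $C^\infty$ link $F$ with $\sup|F-F_0|<\epsilon$ that admits differencing with four periods. Under this link, the conclusions of Theorems 3.1 and 3.2 hold in every regular design with $T=4$.*
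2. *There is $\epsilon_0>0$ such that no link with $\sup|F-\Phi|<\epsilon_0$ admits differencing with $T\le3$ periods. For each such link and each $T\le3$, some regular design has $\mathcal J=0$.*

By part (1), every binary choice model has a neighbor whose response probabilities are uniformly close to its own and whose slope is estimable at the parametric rate. This does not give a root-$n$ estimator under $F_0$ itself, because the asymptotic variance is not controlled as $\epsilon\to0$.

## 5 Conclusion

Fixed effects can be differenced out of some finite binary panel exactly when finitely many patches cover all translates of the link, and the same condition governs whether positive information is guaranteed. With four periods, the links that permit root-$n$ estimation are dense, whereas with three periods they avoid a neighborhood of the probit. We have not determined the shortest panel for a given link or listed the three-period solutions. For links outside Assumption 3.1, our positive result concerns moment conditions and information and does not include an estimator.

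## Appendix A. Proofs for Section 2

Appendix A.1 proves three lemmas, Appendix A.2 proves Theorem 2.1, and Appendix A.3 proves Proposition 2.1.

For $A\subset\mathbb R$, define $N_A(v)$ and $Z_T(A)$ as in Section 2.1, with $\alpha$ restricted to $A$. The set $Z_T(A)$ is closed in $I^T$, by compactness of the unit sphere of $\mathcal M_T$. Let $e(v,\alpha)\in\mathbb R^{2^T}$ be the vector of square-free monomials evaluated at $F(v+\alpha)$. Then $v\in Z_T(A)$ exactly when the vectors $e(v,\alpha)$, $\alpha\in A$, fail to span $\mathbb R^{2^T}$.

### A.1 Lemmas

**Lemma A.1 (Choice of a moment function).** *Let $Z$ be a nonempty subset of $Z_T(A)$. There are an open box $U\subset I^T$ that meets $Z$, nonzero polynomials $M_v\in\mathcal M_T$ for $v\in U$, and a finite-dimensional space $W$ of $C^1$ functions on $I$ with the following properties.*

1. *$M_v\in N_A(v)$ for $v\in U\cap Z$.*
2. *The coefficients of $M_v$ are $C^1$ in $v$. As functions of $v_T$, with the other coordinates fixed, they are restrictions of elements of $W$.*

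**Proof.** Choose $v^0\in Z$ to maximize the dimension $r$ of the span of $\{e(v,\alpha):\alpha\in A\}$, so that $r<2^T$. Choose $\alpha_1,\dots,\alpha_r\in A$ and $r$ monomials for which the corresponding minor is nonzero at $v^0$. It remains nonzero on a box $U$ around $v^0$.

Add one further monomial. Let $M_v(y)$ be the determinant whose first $r$ rows contain these $r+1$ monomials at $F(v+\alpha_i)$ and whose last row contains them at $y$. The added monomial has a nonzero coefficient. For $v\in U\cap Z$, maximality of $r$ places every $e(v,\alpha)$, $\alpha\in A$, in the span of the $e(v,\alpha_i)$, which gives (1). For (2), take $W$ to be the span of the square-free products of the functions $s\mapsto F(\alpha_i+s)$, including the constant. ∎

Whenever we apply Lemma A.1, we write $v=(\bar v,s)$ with $s=v_T$ and decompose $M_v=y_TC_v+D_v$, where $C_v,D_v\in\mathcal M_{T-1}$. For fixed $\bar v$ and $\alpha\in A$, the functions

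$$
w(s)=C_{(\bar v,s)}(F(\bar v+\alpha)),\qquad u(s)=-D_{(\bar v,s)}(F(\bar v+\alpha)) \tag{A.1}
$$

belong to $W$. They satisfy $w(s)F(\alpha+s)=u(s)$ whenever $(\bar v,s)\in U\cap Z$.

We call $W$ *rigid* on a set $S$ if every element that vanishes on a nonempty relatively open subset of $S$ vanishes on $S$. Rigidity passes to nonempty relatively open subsets.

**Lemma A.2 (Rigidity).** *A finite-dimensional space $W$ of functions on a nonempty set $S\subset\mathbb R$ is rigid on $S\cap J$ for some open interval $J$ that meets $S$.*

**Proof.** Choose $J$ to minimize the dimension of $W|_{S\cap J}$. Restriction to any subinterval that meets $S$ preserves this dimension and is therefore injective. ∎

**Lemma A.3 (Analyticity).** *Let $A$ be an open interval, and let $S\subset I$ be nonempty and without isolated points. Let $W$ be a finite-dimensional space of $C^1$ functions on $I$ that is rigid on $S$. Suppose that for each $\alpha\in A$ there are $u,w\in W$ with $w|_S\ne0$ and $w(s)F(\alpha+s)=u(s)$ on $S$. Then $F$ is real analytic near some point of $A+S$.*

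**Proof.** Let $w_1,\dots,w_p\in W$ restrict to a basis of $W|_S$, and put

$$
G(\alpha,s)=\big((F(\alpha+s)w_k(s))_{k\le p},\,(-w_k(s))_{k\le p}\big)\in\mathbb R^{2p}.
$$

Choose $\alpha_0\in A$ to maximize the dimension $r\ge1$ of the span of $\{G(\alpha,s):s\in S\}$. The pair $(w,u)$ for $\alpha_0$ has a coefficient vector $c$ orthogonal to this span. Choose $s_1,\dots,s_r\in S$ such that the vectors $G(\alpha_0,s_i)$ are independent. By rigidity, $w$ is nonzero on a dense subset of $S$, so a small perturbation also gives $w(s_i)\ne0$ for all $i$.

Let $\xi(\alpha)=(F(\alpha+s_i))_{i\le r}$, and let $c(\alpha)$ be the projection of $c$ on the orthogonal complement of the vectors $G(\alpha,s_i)$. Near $\alpha_0$, the vector $c(\alpha)$ is an analytic function of $\xi(\alpha)$, and $c(\alpha_0)=c$. By maximality of $r$, it is orthogonal to $G(\alpha,s)$ for all $s\in S$.

The corresponding functions $w_\alpha,u_\alpha$ therefore satisfy $F(\alpha+s)=u_\alpha(s)/w_\alpha(s)$ for $\alpha$ near $\alpha_0$ and $s\in S$ near $s_i$. Both sides are $C^1$ in $s$, and $s_i$ is not isolated in $S$, so their derivatives agree at $s_i$:

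$$
\xi_i'(\alpha)=(u_\alpha/w_\alpha)'(s_i),\qquad i=1,\dots,r.
$$

The right side is an analytic function of $\xi(\alpha)$. Thus $\xi$ solves an autonomous analytic differential equation and is analytic near $\alpha_0$. ∎

### A.2 Proof of Theorem 2.1

**(1) implies (2).** Fix a patch $(J,V)$ with $\dim V=p$, and choose $q$ with $2^q>\binom{q+2p-1}{q}$. For $v\in J^q$, map $M=\sum_Sc_S\prod_{t\in S}y_t\in\mathcal M_q$ to

$$
(u,w)\longmapsto\sum_Sc_S\prod_{t\in S}u(v_t)\prod_{t\notin S}w(v_t).
$$

The image is a homogeneous polynomial of degree $q$ on the $2p$-dimensional space $V\times V$. The linear map from $M$ to this polynomial therefore has a nontrivial kernel. It depends continuously on $v$, so on an open box where its rank is maximal we can choose a continuous nonzero element $M_v$ of the kernel.

If $\alpha$ fits the patch with the pair $(u,w)$, then

$$
M_v(F(v+\alpha))\prod_tw(v_t)=0
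$$

throughout the box. The product is nonzero on a dense subset, so continuity gives $M_v(F(v+\alpha))=0$ on the entire box.

Now assign a separate block of periods to each patch and multiply the resulting polynomials. The product is nonzero and has degree at most one in each variable. For every $\alpha$, at least one factor vanishes. Hence $Z_T$ contains an open box, where $T$ is the total number of periods.

**(2) implies (1).** We prove by induction on $T$ that, for any $A\subset\mathbb R$, if $Z_T(A)$ has nonempty interior, then finitely many patches cover $A$. For $T=0$, the hypothesis says that a nonzero constant vanishes for every $\alpha\in A$, so $A$ is empty.

For $T\ge1$, apply Lemma A.1 to the interior of $Z_T(A)$ and shrink $U$ to lie in this interior. By Lemma A.2, shrink it further so that $W$ is rigid on its last side $J$. If $C_v=0$ throughout $U$, then $D_v$ is a nonzero element of $N_A(\bar v)$, and the induction hypothesis applies. Otherwise, shrink $U$ so that $C_v\ne0$ throughout, and set

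$$
A_1=\{\alpha\in A:C_v(F(\bar v+\alpha))=0\text{ for all }v\in U\}.
$$

The set $Z_{T-1}(A_1)$ contains the projection of $U$, so finitely many patches cover $A_1$. For $\alpha\in A\setminus A_1$, some choice of $\bar v$ makes the function $w$ in (A.1) nonzero on $J$. Every such $\alpha$ therefore fits the single patch $(J,W|_J)$. This completes the induction, and we take $A=\mathbb R$.

**(2) implies (3).** Let $\tau$ be the least number of periods for which $Z_\tau$ has nonempty interior. Apply Lemma A.1 on a box $U\subset Z_\tau$. Since $Z_{\tau-1}$ is closed and nowhere dense, we can shrink $U$ so that $N(\bar v)=\{0\}$ throughout. Then $C_v\ne0$, and $C_v(F(\bar v+\alpha))$ is not identically zero in $\alpha$.

Fix $h\notin\operatorname{span}(\beta)$. For $x\in\mathcal X^\tau$ with $v=x\beta\in U$, define

$$
\gamma_x(\alpha)=\sum_{t\le\tau}(x_t'h)f(v_t+\alpha)\frac{\partial M_v}{\partial y_t}(F(v+\alpha)).
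$$

Choose $z$ with $z'\beta=0$ and $z'h\ne0$. Adding a small multiple of $z$ to $x_\tau$ leaves $v$ unchanged. It changes $\gamma_x$ by a nonzero multiple of $f(v_\tau+\alpha)C_v(F(\bar v+\alpha))$. Hence there is a point $x^*$ with $\gamma_{x^*}\not\equiv0$.

Differentiating the identity $M_v(F(v+\alpha))=0$ with respect to $v$ gives

$$
\gamma_{x^*}(\alpha)=R(F(x^*\beta+\alpha)),\qquad R=-\sum_{t\le\tau}(x_t^{*\prime}h)\,\frac{\partial M_v}{\partial v_t}\Big|_{v=x^*\beta}\in\mathcal M_\tau,
$$

where the last derivative acts on the coefficients of $M_v$.

Take $T=2\tau$ and split $X$ and $Y$ into two blocks of length $\tau$. For a small neighborhood $\mathcal O$ of $(x^*,x^*)$, the bounded function

$$
M(Y,X)=M_{X^{(1)}\beta}(Y^{(1)})\,R(Y^{(2)})\,\mathbf 1\{X\in\mathcal O\}
$$

belongs to $\mathcal N$. For $x\in\mathcal O$, differentiating its conditional mean with the coefficients held fixed gives

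$$
\mathbb E[M\,h'\ell\mid X=x]=\int\gamma_{x^{(1)}}(\alpha)\,R(F(x^{(2)}\beta+\alpha))\,d\pi(\alpha\mid x).
$$

The terms that differentiate the second factor disappear because the first factor has conditional mean zero.

At $(x^*,x^*)$, the integral equals $\int\gamma_{x^*}^2\,d\pi$, which is positive because $\pi$ has full support. The integral is continuous in $x$. Indeed, $\gamma_x(\alpha)$ is a polynomial in $F(x\beta+\alpha)$ with continuous coefficients, $F$ is Lipschitz, and $\pi$ is weakly continuous. After shrinking $\mathcal O$, we obtain $\mathbb E[M\,h'\ell]>0$. Thus $h'\ell$ has a nonzero projection on $\mathcal N$, which means that $h'\mathcal Jh>0$.

**(3) implies (4), and (4) implies (2).** The first implication follows from $K\ge2$. For the second, suppose that $Z_T$ has empty interior. The map $x\mapsto x\beta$ is continuous and open, so $\{x\in\mathcal X^T:x\beta\notin Z_T\}$ is open and dense. Let $X$ be uniform on this set, and let $\alpha$ be an independent standard normal variable. This design is regular and has $\mathcal N=\{0\}$, so $\mathcal J=0$. ∎

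### A.3 Proof of Proposition 2.1

Suppose that $Z_T$ has positive measure, and fix $\alpha_0$. We show that $F$ is analytic near a point of $\alpha_0+I$ and that one patch covers a neighborhood of $\alpha_0$. By compactness, this rules out both hypotheses of the proposition. The assertion about $\mathcal J$ then follows from (2.1), because $X\beta$ is absolutely continuous.

Choose an open interval $I'$ with closure in $I$ such that $Z_T\cap I'^T$ has positive measure. Choose an open interval $A_0\ni\alpha_0$ with $I'+A_0-\alpha_0\subset I$. Let $\tau\ge1$ be the least integer such that $Z_\tau(A)\cap I'^\tau$ has positive measure for some open interval $A\subset A_0$, and fix such an $A$. Discard a null set from this intersection to obtain a set $Z$ whose nonempty relatively open subsets all have positive measure. Apply Lemma A.1 to $Z$.

By minimality of $\tau$, applied to intervals with rational endpoints, almost every $\bar v\in I'^{\tau-1}$ satisfies

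$$
N_{A'}(\bar v)=\{0\}\qquad\text{for every open interval }A'\subset A. \tag{A.2}
$$

By Fubini's theorem, we can fix such a $\bar v$ whose section $S=\{s:(\bar v,s)\in U\cap Z\}$ has positive measure. Discarding a null set and using Lemma A.2, we may assume that $S$ has no isolated points and that $W$ is rigid on $S$.

Fix $s^0\in S$. By (A.2), the polynomial $C_{(\bar v,s^0)}$ is nonzero, since otherwise $D_{(\bar v,s^0)}$ would be a nonzero element of $N_A(\bar v)$. Again by (A.2), $C_{(\bar v,s^0)}(F(\bar v+\alpha))\ne0$ on some open interval $A'\subset A$. Lemma A.3 and (A.1) give $\alpha_1\in A'$ and $s_1\in S$ such that $F$ is analytic near $\alpha_1+s_1\in\alpha_0+I$.

Next choose open intervals $A''\subset A'$ around $\alpha_1$ and $J\subset I'$ around $s_1$ such that $F$ is analytic on $A''+J$. For any $2^\tau$ points $\alpha^i\in A''$, the determinant of the vectors $e((\bar v,s),\alpha^i)$ is analytic in $s\in J$. It vanishes on $S\cap J$, which accumulates at $s_1$, so it vanishes on $J$. Hence $\{\bar v\}\times J\subset Z_\tau(A'')$.

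Apply Lemmas A.1 and A.2 to this set. The argument of the preceding paragraphs, using (A.1) and (A.2), gives a patch $(J',V)$ with $J'\subset J$ that is fitted by every $\alpha$ in an open subinterval of $A''$. Let $\alpha_2$ lie in this subinterval. Translating the patch by $\alpha_2-\alpha_0$ gives a patch inside $I$ that is fitted by every $\alpha$ near $\alpha_0$. ∎

## Appendix B. Proofs for Section 3

Appendix B.1 computes the three conditional moments and proves Theorem 3.1. Appendix B.2 uses this computation to prove Theorem 3.2.

### B.1 Proof of Theorem 3.1

Fix $x\in\mathcal D$ and put $v=x\beta$. For every $\alpha$, at least one of the intervals $[v_1+\alpha,v_2+\alpha]$ and $[v_3+\alpha,v_4+\alpha]$ misses $H$. To see this, suppose that the first meets $(jd,jd+\eta)$. Then $v_2+\alpha>jd$ and $v_1+\alpha<jd+\eta$, so (3.1) gives

$$
jd+\eta<v_3+\alpha<v_4+\alpha<(j+1)d.
$$

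Define

$$
\Delta_1(\alpha)=e^{L(v_2+\alpha)-L(v_1+\alpha)}-a_1(\beta),\qquad \Delta_2(\alpha)=e^{L(v_4+\alpha)-L(v_3+\alpha)}-a_2(\beta).
$$

Assumption 3.1 and the preceding observation give $\Delta_1,\Delta_2\ge0$ and $\Delta_1\Delta_2=0$.

Write $F_t=F(v_t+\alpha)$ and $\delta_i=a_i(\beta)-a_i(b)$. Direct calculation gives $\mathbb E[g_{12}(b)\mid x,\alpha]=F_1(1-F_2)(\Delta_1+\delta_1)$, and similarly for $g_{34}$. Let

$$
d\nu=F_1(1-F_2)F_3(1-F_4)\,d\pi(\alpha\mid x),\qquad \mu_0=\int d\nu>0,\qquad \mu_i=\int\Delta_i\,d\nu\ge0\quad(i=1,2).
$$

Conditional independence of the two pairs yields

$$
\mathbb E[m_0(b)\mid x]=\delta_1\mu_2+\delta_2\mu_1+\delta_1\delta_2\mu_0,\qquad \mathbb E[m_i(b)\mid x]=\mu_i+\delta_i\mu_0\quad(i=1,2). \tag{B.1}
$$

Thus (3.2) holds at $b=\beta$.

If $b\ne\beta$, then $z_k'(b-\beta)\ne0$ for some $k$. On a neighborhood of $x^k$, which has positive probability, $\delta_1$ and $\delta_2$ are nonzero and have the same sign. If both are positive, the first expression in (B.1) is positive. If both are negative and the inequalities in (3.2) hold, then $\mu_2\ge-\delta_2\mu_0>0$ and

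$$
\mathbb E[m_0(b)\mid x]=\delta_2(\mu_1+\delta_1\mu_0)+\delta_1\mu_2<0.
$$

In either case (3.2) fails. ∎

### B.2 Proof of Theorem 3.2

Let $Q$ be the population version of $\widehat Q$. Every open subset of $\mathcal D_0$ is a countable disjoint union of the cubes $R_j$. By regularity of finite Borel measures, $Q(b)=0$ is therefore equivalent to (3.2). Theorem 3.1 shows that $\beta$ is the unique zero of $Q$.

On $\mathcal D_0$, the functions $m_i(b)$ and their first two derivatives are bounded uniformly over $B$. The uniform law of large numbers for each cube and the summability of $2^{-j}$ give $\sup_B|\widehat Q-Q|\to_p0$. Since $Q$ is continuous and $B$ is compact, $\tilde\beta\to_p\beta$.

By (B.1), row $k$ of $\Gamma$ is the transpose of

$$
-\lambda\,\mathbb E\big[\mathbf 1\{X\in\mathcal D_k\}\{a_1(\beta)\mu_2(X_2-X_1)+a_2(\beta)\mu_1(X_4-X_3)\}\big].
$$

Because $L'>\lambda$ on an open interval, $\Delta_1$ is positive on a nonempty open set. Full support of $\alpha$ then gives $\mu_1>0$. Row $k$ is consequently a nonzero multiple of a weighted average of vectors within $\rho$ of $z_k$. The choice of $\rho$ makes the rows independent.

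The function $\psi$ is twice continuously differentiable with bounded derivatives, $\mathbb E[\psi(\beta)]=0$, and $\Gamma$ is nonsingular. Under these conditions, a consistent sequence of roots exists with probability tending to one, and every consistent sequence of roots has the stated normal limit (van der Vaart, 1998, Theorems 5.41 and 5.42). The root closest to $\tilde\beta$ is consistent because $\tilde\beta$ is. Consistency of the covariance estimator follows from the uniform law of large numbers. ∎

## Appendix C. Proof of Theorem 4.1

Appendix C.1 constructs the approximating links. Appendix C.2 shows that three-period differencing forces analyticity away from finitely many points and then passes to the limit.

### C.1 Density with four periods

We first verify Assumption 3.2. Let $b_-$ and $b_+$ be the minimum and maximum of $\omega'b$ on $B$. Fix $x_0\in\mathcal X$, and for small $c>0$ put $d=2cb_+$ and $\eta=cb_-/2$. Choose linearly independent vectors $z_k$ with $z_k'b>0$ on $B$, which is possible by taking their directions close to $\omega$. If they are short enough, the points

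$$
x^k=(x_0,\ x_0+z_k,\ x_0+c\omega,\ x_0+c\omega+z_k)
$$

lie in $\mathcal X^4$ and satisfy (3.1) for all $b\in B$. Assumption 3.2 therefore holds in every regular design, and $d$ can be made arbitrarily small.

Mixing $F_0$ with a small normal component, we may assume that $L_0=\log\{F_0/(1-F_0)\}$ is finite and strictly increasing. Choose $R$ such that $F_0(-R)$ and $1-F_0(R)$ are below $\epsilon/4$. Take $d\le1$ and an integer $k_0$ with $R\le k_0d\le R+1$. Let $\chi$ be a nondecreasing $C^\infty$ function that equals zero on $(-\infty,0]$ and one on $[1,\infty)$, and define

$$
L(s)=L_0(-k_0d)+\lambda s+\sum_{j=-k_0}^{k_0-1}\{L_0((j+1)d)-L_0(jd)\}\,\chi\!\left(\frac{s-jd}{\eta}\right).
$$

Then $F=e^L/(1+e^L)$ is a $C^\infty$ link that satisfies Assumption 3.1.

For $-k_0\le j<k_0$ and $s\in[jd,(j+1)d]$, both $L(s)-\lambda s$ and $L_0(s)$ lie between $L_0(jd)$ and $L_0((j+1)d)$. Taking $d$ and $\lambda$ small gives $|F-F_0|<\epsilon/4$ on $[-R,R]$. Monotonicity then gives $\sup|F-F_0|<\epsilon$.

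Theorems 3.1 and 3.2 now apply. Moreover, Appendix B.1 shows that $Z_4$ contains the nonempty open set of indices in $I^4$ that satisfy (3.1). This proves part (1).

### C.2 Failure with three periods

Suppose that $F$ admits differencing with at most three periods. We first show that it is analytic outside at most four points.

Let $\tau$ be the least number of periods with differencing. Since $F$ is not constant, $\tau\in\{2,3\}$. Apply Lemma A.1 on a box $U\subset Z_\tau$. Shrink $U$ so that no subvector of length $\tau-1$ of any $v\in U$ lies in $Z_{\tau-1}$, and so that $W$ is rigid on the last side of $U$. In particular, $C_v\ne0$. We claim that, for each $v\in U$,

$$
C_v(F(\bar v+\alpha))=0\quad\text{for at most four values of }\alpha. \tag{C.1}
$$

For $\tau=2$, this holds because $C_v$ is affine and $F$ is strictly increasing.

For $\tau=3$, the polynomial $M_v$ is irreducible. Otherwise it would have two nonconstant factors in disjoint variables, one of which involves a single variable. That factor vanishes at $F(v+\alpha)$ for at most one $\alpha$. By continuity, the other factor vanishes for every $\alpha$, which contradicts the choice of $U$. Hence $C_v$ and $D_v$ are coprime. Their degrees are at most two, so Bézout's theorem bounds their common zeros by four. Each $\alpha$ in (C.1) gives a common zero, and distinct values give distinct zeros. This proves (C.1).

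Let $\Omega$ be the open set on which $F$ is analytic. Fix $v\in U$ and any $\alpha$ outside the set in (C.1). By (A.1), Lemma A.3 applies to arbitrarily short intervals around $\alpha$ and $v_\tau$. Thus $\Omega$ is dense.

Now let $z\notin\Omega$. For a dense set of $v\in U$, all the points $z+v_t-v_\tau$ with $t<\tau$ belong to $\Omega$. For such a $v$, the function $C_v(F(\bar v+\alpha))$ must vanish at $\alpha=z-v_\tau$. Otherwise the identity

$$
F(v_\tau+\alpha)=-\frac{D_v(F(\bar v+\alpha))}{C_v(F(\bar v+\alpha))}
$$

would make $F$ analytic near $z$. By continuity, the same vanishing holds for every $v\in U$. Fixing one $v$ and using (C.1) shows that there are at most four such points $z$.

Finally, suppose that links $F_n$ admit differencing with at most three periods and converge uniformly to $\Phi$. Adding unused periods if necessary, each $F_n$ has a set $Z_3$ with nonempty interior. Consider five disjoint translates of $I+(-1,1)$. Along a subsequence, all the $F_n$ are analytic on the same translate, say $\alpha_*+I+(-1,1)$.

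For any $\alpha_1,\dots,\alpha_8\in(\alpha_*-1,\alpha_*+1)$, the determinant of the vectors $e(v,\alpha_i)$ computed from $F_n$ is analytic on $I^3$. It vanishes on an open set and hence on all of $I^3$. Passing to the limit shows that the same determinants vanish for $\Phi$.

For every $v\in I^3$, some nonzero $M\in\mathcal M_3$ therefore satisfies $M(\Phi(v+\alpha))=0$ on $(\alpha_*-1,\alpha_*+1)$, and by analyticity on $\mathbb R$. This contradicts Example 2.2 and proves the existence of $\epsilon_0$. The design with zero information is the one constructed at the end of Appendix A.2. ∎

## References

Bonhomme, S. (2012). Functional differencing. *Econometrica* 80, 1337–1385.

Chamberlain, G. (2010). Binary response models for panel data: Identification and information. *Econometrica* 78, 159–168.

Davezies, L., X. D'Haultfœuille, and M. Mugnier (2023). Fixed-effects binary choice models with three or more periods. *Quantitative Economics* 14, 1105–1132.

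Domínguez, M. A., and I. N. Lobato (2004). Consistent estimation of models defined by conditional moment restrictions. *Econometrica* 72, 1601–1615.

Honoré, B. E., and M. Weidner (2025). Moment conditions for dynamic panel logit models with fixed effects. *The Review of Economic Studies*. arXiv:2005.05942.

Johnson, E. G. (2004). Identification in discrete choice models with fixed effects. Working paper, Bureau of Labor Statistics.

Manski, C. F. (1987). Semiparametric analysis of random effects linear models from binary panel data. *Econometrica* 55, 357–362.

Rasch, G. (1960). *Probabilistic Models for Some Intelligence and Attainment Tests*. Danish Institute for Educational Research.

Ritt, J. F. (1927). Real functions with algebraic addition theorems. *Transactions of the American Mathematical Society* 29, 361–368.

Sauer, N. (1972). On the density of families of sets. *Journal of Combinatorial Theory, Series A* 13, 145–147.

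van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.

Zhu, Y. (2022). New possibilities in identification of binary choice models with fixed effects. arXiv:2206.10475.
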